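\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[The optimal Strichartz loss on polygons]{The optimal loss in Strichartz estimates for the Schr\"odinger equation on polygonal domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

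\begin{document}

\begin{abstract}
Blair, Ford, Herr and Marzuola proved Strichartz estimates on polygons with a loss of $1/p$ derivatives, and expected a smaller loss to suffice. We strictly improve their estimate on every polygon. The gain is a power of the logarithm for almost every polygon. It is a power of the frequency for almost every rational polygon, and for all rational triangles and regular polygons. We also prove that the exponent $1/p$ is optimal for the class of all polygons: for each $\ep>0$ there is a simply connected rational polygon on which at least $1/p-\ep$ derivatives are lost.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^2$ be a polygon, meaning a compact connected region bounded by finitely many segments, and let $\Delta\ge0$ be its Dirichlet or Neumann Laplacian. With $D_t=-i\partial_t$, the function $u=e^{-it\Delta}f$ solves
\begin{equation}
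(D_t+\Delta)u=0,\qquad u(0)=f.
\end{equation}
We ask for which $s$ it obeys the Strichartz estimate
\begin{equation}\label{eq:str}
\|u\|_{L^p([0,1];L^q(\Omega))}\le C\|f\|_{H^s(\Omega)}.
\end{equation}
Here $\|f\|_{H^s}=\|(1+\Delta)^{s/2}f\|_{L^2}$, and $(p,q)$ is \emph{admissible}: $2<p<\infty$ and $\frac1p+\frac1q=\frac12$.

On the plane one may take $s=0$. On closed surfaces, Burq, G\'erard and Tzvetkov \cite{BGT} obtained $s=1/p$. Blair, Ford, Herr and Marzuola \cite{BFHM} proved the same for all polygons, using Ford's estimates on flat cones \cite{Ford}, and stated their belief that this loss comes only from the method. Smaller losses are known on flat tori \cite{B93,BD,HK} (see also \cite{Quinn}), and hence on the few polygons that unfold to a torus. There is no loss outside suitable polygonal obstacles \cite{BMW}, and there is a logarithmic gain on smooth manifolds of nonpositive curvature \cite{BHS,HS}. We know of no earlier improvement of \cite{BFHM} for compact polygons with diffracting corners.

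Call $\Omega$ \emph{rational} if the directions of its sides differ by rational multiples of $\pi$. Our results are the following.

\begin{theorem}\label{thm:gain}
For every polygon $\Omega$ and every admissible $(p,q)$ there is a nonincreasing function $\omega:[0,\infty)\to(0,1]$, tending to $0$ at infinity, such that
\begin{equation}\label{eq:gain}
\|e^{-it\Delta}f\|_{L^p([0,1];L^q(\Omega))}\le C\,\|\omega(\sqrt\Delta)f\|_{H^{1/p}(\Omega)}.
\end{equation}
Moreover, the following hold with some $c=c(\Omega,p)>0$.
\begin{enumerate}
\item If the vertices have algebraic coordinates, one can take $\omega(\la)=(\log(e+\la))^{-c}$. The same is true for almost every choice of vertices.
\item If $\Omega$ is rational and its vertices have algebraic coordinates, then \eqref{eq:str} holds with $s=\frac1p-c$. The same is true for almost every rational polygon with prescribed side directions.
\end{enumerate}
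\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $\ep>0$ there is a simply connected rational polygon on which \eqref{eq:str} fails, for both boundary conditions, whenever $(p,q)$ is admissible and $s<\frac1p-\ep$.
\end{theorem}

\begin{remark}
For each admissible pair, $1/p$ is therefore the least $s$ for which \eqref{eq:str} holds on all polygons. Yet no single polygon saturates this estimate. Up to similarity, part (2) covers all rational triangles and all regular polygons.
\end{remark}

\begin{remark}
The constant $c$ is small and we do not optimize it. The number of sides in Theorem \ref{thm:sharp} grows as $\ep\to0$. We do not decide whether each individual polygon admits some power gain.
\end{remark}

As in \cite{BFHM}, we double $\Omega$ to obtain a Euclidean surface with conical singularities (ESCS). Section \ref{sec:escs} attaches to any such surface a finite increasing function $\cD(n)$, which measures how close a nontrivial holonomy of length $n$ can come to the identity. We say that $f$ \emph{has frequency} $\la$ if its spectrum with respect to $\sqrt\Delta$ lies in $[\la/4,4\la]$. Theorem \ref{thm:gain} is a consequence of the next result.

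\begin{theorem}\label{thm:escs}
Let $X$ be a compact ESCS and let $(p,q)$ be admissible. There are $c,C_0>0$ such that, if $f$ has frequency $\la\ge\cD(n)^{C_0}$, then
\begin{equation}\label{eq:escs}
\|e^{-it\Delta}f\|_{L^p([0,1];L^q(X))}\lesssim n^{-c}\la^{1/p}\|f\|_{L^2(X)}.
\end{equation}
\end{theorem}

The loss in \cite{BFHM} comes from adding estimates on $\la$ time intervals of length $1/\la$. An interval contributes substantially only if the solution correlates with a wave packet during it. Cone points cut a packet transversally, but it keeps dispersing along its direction of travel, so this happens on few intervals. Combining an inverse Strichartz theorem with such a decay statement is an idea from concentration compactness; compare \cite{IP}.

For Theorem \ref{thm:sharp} we use very small holonomies to cancel the dispersion. Thin cylinders of periodic trajectories act as almost lossless beam splitters, through the Talbot effect \cite{BK}. Feedback loops turn these into filters of adjustable phase. Both devices are known in integrated optics \cite{SP,ML}. Less concentrated quasimodes on periodic cylinders appear in \cite{BS,FU}.

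\section{Euclidean surfaces with conical singularities}\label{sec:escs}

A compact ESCS is a closed surface $X=X_0\sqcup P$ with a flat metric on $X_0$, where $P$ is finite and each of its points has a neighborhood isometric to the tip of a flat cone. Its Laplacian is the Friedrichs extension from $C_c^\infty(X_0)$. Two copies of a polygon glued along the boundary form an ESCS. The Dirichlet and Neumann flows are the odd and even parts of the flow on this double.

We use two results from \cite{BFHM}. First, if $f$ has frequency $\la\geq1$, then
\begin{equation}\label{eq:short}
\|e^{-it\Delta}f\|_{L^p([0,1/\la];L^q(X))}\lesssim\|f\|_2.
\end{equation}
Second, by the squarefunction estimate, $\|u\|_{L^pL^q}^2$ is controlled by the sum of the squared norms of the dyadic frequency pieces of $u$.

Cover $X_0$ by finitely many charts $\kappa_i$. Each is an isometry onto a small disc, or onto a small sector of opening less than $\pi$ whose vertex corresponds to a point of $P$. The transition maps are locally given by a finite symmetric set $\Gamma_1$ of Euclidean motions containing the identity. Let $\Gamma_n$ be the set of products of at most $n$ of them. For $g(x)=Ax+b$ put $|g|=\|A-I\|+|b|$, and define
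\[
\cD(n)=n+\max\{|g|^{-1}:g\in\Gamma_n,\ g\ne\mathrm{id}\},
\]
with $\max\emptyset=0$. The elements of $\Gamma_{n/2}$ have size $O(n)$ and are $1/\cD(n)$-separated, so $\#\Gamma_{n/2}\lesssim\cD(n)^5$.

An \emph{unfolding of size} $L$ is a local isometry $\iota$ from a planar region into $X_0$, obtained by continuing some $\kappa_i^{-1}$ along polygonal paths with at most $L$ segments and length at most $L$. A segment turns through an angle less than $\pi$ as it passes a cone point. Such a path is therefore covered by a chain of $O(L)$ charts. If $L\ll n$ and $R=\cD(n)$, we conclude:
\begin{itemize}
\item[(U1)] Unfoldings of size $L$ are locally of the form $\kappa_j^{-1}\circ g$ with $g\in\Gamma_{n/2}$. In total there are at most $R^C$ such expressions, and at most $R^C$ points of the plane at which these unfoldings run into $P$.
\item[(U2)] The push-forward $\iota_*$, given by summing over preimages, has $L^2$ norm at most $R^C$. It commutes with $\Delta$ on compactly supported functions.
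\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:gain}, assuming Theorem \ref{thm:escs}]
Let $n(\la)$ be the largest $n$ with $\cD(n)^{C_0}\le\la/4$, or $1$ if there is none. Then $n(\la)\to\infty$, and the squarefunction estimate gives \eqref{eq:gain} with $\omega=n^{-c}$. It remains to show that $\cD(n)\le e^{Cn^2}$ in case (1) and $\cD(n)\lesssim n^C$ in case (2). Choose the charts by unfolding $\Omega$, so that $\Gamma_n$ consists of words of length $O(n)$ in the reflections across its sides.

In case (1), multiply the entries of $g-\mathrm{id}$ by a suitable product of $O(n)$ squared side lengths. They become integer polynomials in the vertex coordinates, of degree $O(n)$ and height $e^{O(n)}$. At a fixed algebraic point their nonzero values have modulus at least $e^{-Cn}$, by Liouville's inequality. For the metric statement we argue as in \cite{KR}. On a fixed cube, a nonzero polynomial of this kind has supremum norm at least $e^{-Cn}$. By the Remez inequality \cite{BG}, the set where its modulus is below $e^{-An^2}$ has measure $O(e^{-cAn})$. There are $e^{O(n)}$ words, so the Borel--Cantelli lemma applies for large $A$.

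In case (2), rotate $\Omega$ so that its unit normals are roots of unity. Let $d_j$ be the signed distances of the side lines from the origin. The linear parts of the words form a finite group. A word with trivial linear part is a translation by $\sum d_j\alpha_j$, where each $\alpha_j$ is a sum of $O(n)$ roots of unity of fixed order. There are $O(n^C)$ such linear forms, and each nonzero $\alpha_j$ satisfies $|\alpha_j|\gtrsim n^{-C}$. Borel--Cantelli gives the claim for almost all $(d_j)$, and Liouville's inequality gives it for algebraic $(d_j)$.
\end{proof}

\section{Strichartz estimates}\label{sec:str}

We now prove Theorem \ref{thm:escs}. By \eqref{eq:short} we may assume that $n$ is large. Put
\[
T=\lfloor n^{1/4}\rfloor,\qquad R=\cD(n)\le\la^{1/C_0}.
\]
Then (U1) and (U2) apply to unfoldings of size $O(T^3)$. Constants $C$ may change from line to line. The constant $C_0$ is chosen last, so every factor $R^C$ is an arbitrarily small power of $\la$.

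\begin{definition}
A \emph{packet} is a function $\phi(x)=r^{-1}e^{ix\cdot\xi}\,b((x-x_0)/r)$, where the disc $B(x_0,r)$ lies in a chart, $b\in C_c^\infty(B(0,1))$, $\|b\|_{C^2}\le1$, and
\begin{equation}\label{eq:packet}
r\le\la^{-1/2},\qquad \la/T\le|\xi|+1/r\le T\la,\qquad \dist(x_0,P)\ge T^{-2}|\xi|r^2.
\end{equation}
\end{definition}

Let $u=e^{-it\Delta}f$, where $f$ has frequency $\la$ and $\|f\|_2=1$.

\begin{proposition}\label{prop:conc}
There is $c_1>0$ with the following property. Suppose that $|I|=1/\la$ and $\|u\|_{L^4(I\times X)}\ge\delta$, where $T^{-c_1}\le\delta\le c_1$. Then $|\langle u(t),\phi\rangle|\ge\delta^C$ for some $t\in I$ and some packet $\phi$.
\end{proposition}

\begin{proposition}\label{prop:corr}
If $\phi,\phi'$ are packets and $1\le\la|t|\le T$, then
\[
|\langle e^{-it\Delta}\phi,\phi'\rangle|\lesssim(\la|t|)^{-1/2}.
\]
\end{proposition}

These propositions imply the theorem. Divide $[0,T/\la]$ into $T$ equal intervals, and suppose that $u$ has $L^4$ norm at least $\delta$ on exactly $N$ of them. Choose $t_j$ and $\phi_j$ for each of these. For suitable unimodular constants $e_j$,
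\[
N\delta^C\le\Big\|\sum_je_je^{it_j\Delta}\phi_j\Big\|_2\lesssim\Big(\sum_{j,k}(1+|j-k|)^{-1/2}\Big)^{1/2}\lesssim N^{3/4}.
\]
Thus $N\lesssim\delta^{-C}$. Taking $\delta$ to be a small negative power of $T$ and using \eqref{eq:short}, we get
\[
\|u\|_{L^4([0,T/\la]\times X)}^4\lesssim\delta^{-C}+\delta^4T\lesssim T^{1-c}.
\]
Summing over $O(\la/T)$ translates proves \eqref{eq:escs} for $p=4$. For $p>4$, interpolate with conservation of mass. For $p<4$, interpolate with the bound that \eqref{eq:short} gives on $[0,1]$ for an exponent in $(2,p)$.

We postpone Proposition \ref{prop:corr} to Section \ref{sec:corr}.

\begin{proof}[Proof of Proposition \ref{prop:conc}]
\emph{Transfer to the plane.} Take a partition of unity in which each member $\chi$ is either supported in a chart away from $P$, or radial and supported near a cone point. In the first case put $w=\chi u$. In the second, let $u^\circ$ be the angular mean of $u$, and consider two kinds of function on $\RR^2$:
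\begin{itemize}
\item the radial function $w=\chi u^\circ$;
\item $w=\chi\psi(\theta)(u-u^\circ)$, extended to be odd under $x\mapsto-x$, where $\psi$ runs over an angular partition of unity subordinate to the sector charts.
\end{itemize}
One of these finitely many functions has $\|w\|_{L^4(I\times\RR^2)}\gtrsim\delta$.

On every flat cone, including the plane, one has the smoothing estimate (compare \cite{BPST})
\begin{equation}\label{eq:kato}
\big\||x|^{-1}|D_\theta|^{1/2}e^{-it\Delta}h\big\|_{L^2_{t,x}}\lesssim\|h\|_2.
\end{equation}
It follows by separating variables, applying Plancherel's theorem in $t$, and using $\int_0^\infty J_\nu(r)^2\,dr/r=1/(2\nu)$.

Now $\|[\Delta,\chi]u\|_2\lesssim\la$, so by Duhamel's formula the bound \eqref{eq:kato} also holds for $\chi u$ on $I$. The commutator $[\partial_\theta^2,\psi]$ maps $H^{1/2}$ to $H^{-1/2}$, and odd functions have angular mean zero. Hence each $w$ satisfies
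\[
(D_t+\Delta)w=F_1+|x|^{-1}|D_\theta|^{1/2}F_2,\qquad \|F_1\|_{L^1(I;L^2)}+\|F_2\|_{L^2(I\times\RR^2)}\lesssim1.
\]
This equation holds across the origin, because all its terms lie in $H^{-1}(\RR^2)$ by Hardy's inequality for nonzero angular modes. The planar Strichartz estimate, the dual of \eqref{eq:kato} and the Christ--Kiselev lemma \cite{CK} now give $\|w\|_{L^4}\lesssim1$, together with the following property.
\begin{itemize}
\item[$(*)$] For $0<\ep<1$, the interval $I$ splits into $O(\ep^{-2})$ intervals, on each of which $w$ is within $\ep$ of a free solution of mass $O(1)$, in $L^4_{t,x}\cap L^\infty_tL^2_x$.
\end{itemize}
This property is invariant under the \emph{symmetries}: space-time translations, $L^2$-scalings and Galilean boosts.

\emph{Locating a box.} Take $\ep=\delta^3$ in $(*)$. On one of the intervals, say $I'$, we have $\|w\|_{L^4}\gtrsim\delta^{5/2}\gg\ep$. Let $v$ be the corresponding free solution.

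We use the planar inverse Strichartz theorem \cite{B98,MVV}; see also \cite[\S4]{KV}. It provides $\vartheta>0$ and a free solution $G_0$ with normalized Schwartz data such that every free solution of mass $O(1)$ obeys
\[
\|v\|_{L^4(\RR^{1+2})}\lesssim\sup_G|\langle v(0),G(0)\rangle|^\vartheta,
\]
where $G$ runs over the images of $G_0$ under symmetries. By repeatedly subtracting orthogonal projections, we can write $v$ as a combination of $\ep^{-C}$ such $G$ with bounded coefficients, up to an $L^4$ error $\ep$. Pairing with $|w|^2w$ shows that
\[
\int_{I'}\int|w|^3|G|\,dx\,dt\ge\delta^C
\]
for one of them.

Apply a symmetry so that $G=G_0$. Then $|G|\lesssim(1+|t|+|x|)^{-1}$ and $|I'|\ge\delta^C$, and the former origin moves with some velocity $-2\xi$. On the set within distance $\eta(1+|\xi|)$ of this moving point, the $L^4$ norm of $G$ is $O(\eta^{1/4})$. To see this, integrate first in $x$ if $|\xi|\le1$, and first in $t$ otherwise. With $\eta=\delta^C$, we may therefore discard this set, and also the set $|t|+|x|\ge\delta^{-C}$.

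Cover the remainder by $\delta^{-C}$ boxes $J\times B(y,\varrho/2)$ meeting it, where $J\subset I'$, $|J|=\varrho^2$ and $\varrho=\delta^{C'}\ll\eta$. On one box $\iint|w|^3\ge\delta^C$, and so $\iint|w|^2\ge\delta^C$ by Cauchy--Schwarz. Throughout this box, the distance to the former origin is much larger than $\varrho+|\xi|\varrho^2$. Rescale and translate so that $\varrho=1$ and $y=0$.

\emph{Locating a frequency.} Let $\varphi\in C_c^\infty(B(0,1))$ equal $1$ on $B(0,\frac12)$. Free solutions obey the local smoothing estimate $\|\varphi v\|_{L^2(J;H^{1/2})}\lesssim\|v(0)\|_2$ \cite{CS}. With $(*)$, this gives for every $\ep'\in(0,1)$
\[
\|\mathbf 1_{|D|>\Lambda}(\varphi w)\|_{L^2(J\times\RR^2)}\lesssim\ep'+(\ep')^{-1}\Lambda^{-1/2}.
\]
Consequently $|\widehat{\varphi w}(t,\zeta)|\ge\delta^C$ for some $t\in J$ and some $|\zeta|\le\delta^{-C}$.

Undo the symmetries, absorb $e^{ix\cdot\zeta}$, $\chi$ and $\psi$ into $b$, and normalize $b$. Recall that $u^\circ$ is an average of rotations of $u$. After a rotation about the cone point if necessary, we obtain $\phi$ of the required form with $|\langle u(t),\phi\rangle|\ge\delta^C$ and $r^2\le|I|$.

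The bound $\|u(t)\|_4\lesssim\la^{1/2}$, an integration by parts, and the spectral localization of $u$ give, respectively, the three bounds in
\[
|\langle u(t),\phi\rangle|\lesssim\min\Big\{(\la r)^{1/2},\ \frac{\la+1/r}{|\xi|},\ \frac{|\xi|+1/r}{\la}\Big\}.
\]
They imply the second condition in \eqref{eq:packet} when $c_1$ is small. Near a cone point, the third condition holds by our choice of box. Elsewhere it holds because $T^{-2}|\xi|r^2\le1/T$.
\end{proof}

\section{The wave packet estimate}\label{sec:corr}

This section proves Proposition \ref{prop:corr}. By taking adjoints and complex conjugates, we may assume that $t>0$ and that the radii satisfy $r\le r'$. Let $S=R^A$, where $A$ is a large constant. Errors are measured in $L^2$.

\subsection*{Narrow packets}
Suppose first that $r\le S^{-6}\la^{-1/2}$. We show that $\phi$ becomes a spreading spherical wave.

Cut off the planar evolution of $\phi$ to the disc of radius $S^2r$ about $x_0+2t\xi$. By Duhamel's formula this causes an error $O(1/S)$ up to time $Sr^2$. The moving disc embeds in $X_0$ as long as its center is at distance at least $C_XS^2r$ from $P$, where $C_X$ depends only on $X$. There are two possibilities.
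\begin{itemize}
\item This remains so up to time $Sr^2$. We set $o=x_0$, $t_0=0$, $h=\phi$ and $\rho=r$.
\item The center first comes that close to a cone point $o$ at a time $t_0\in[0,Sr^2]$. We let $h$ be the cut-off solution at that time, and set $\rho=2C_XS^2r$.
\end{itemize}
Regard $h$ as a function on the tangent cone at $o$. It is supported in $|x|\le\rho$, and $\|\nabla h\|_2\lesssim T\la$. Put $t_1=S\rho^2$. In both cases
\begin{equation}\label{eq:start}
e^{-i(t_0+t_1)\Delta}\phi=\exp_*(\chi e^{-it_1\Delta}h)+O(1/S),\qquad \|(1-\chi)e^{-it_1\Delta}h\|_2\lesssim1/S.
\end{equation}
Here $\exp$ is the exponential map at $o$, and it is defined and injective on $\supp\chi$. In the first case $\chi$ is the moving cutoff. In the second it is a fixed cutoff near $o$, which costs $O(T\la t_1)$.

On a flat cone, Weber's integral (see \cite{Ford}) gives
\begin{equation}\label{eq:factor}
e^{-it\Delta}h(x)=(2t)^{-1}e^{i|x|^2/4t}\,\mathcal F\big(e^{i|\cdot|^2/4t}h\big)(x/2t).
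\end{equation}
On each angular mode, $\mathcal F$ is a unimodular constant times the Hankel transform. It is unitary and interchanges $\Delta$ with $|x|^2$. Thus $g=\mathcal Fh$ satisfies
\[
\|\nabla g\|_2\lesssim\rho,\qquad\|\Delta g\|_2\lesssim\rho^2,\qquad\||\zeta|g\|_2\lesssim T\la.
\]
By the trace inequality, the $L^2$ norm of $g$ on the $d$-neighborhood of a ray is $O((d\rho)^{1/2})$.

By (U1), at most $R^C$ rays from $o$ meet $P$ within distance $5T^3$. Put $d=S^{-1/4}/\rho$. Choose a cutoff $\psi$ that removes $d$-neighborhoods of these rays and of the origin, as well as the region $|\zeta|\ge2T^2\la$. We can arrange that
\[
\|(1-\psi)g\|_2\lesssim T^{-1}+R^CS^{-1/8},\qquad\|\Delta(\psi g)\|_2\le R^CS^{1/2}\rho^2.
\]

Write $V_a(t,x)=(2t)^{-1}e^{i|x|^2/4t}a(x/2t)$. Then $\|(D_t+\Delta)V_a\|_2=(2t)^{-2}\|\Delta a\|_2$. By (U2), $\exp_*V_{\psi g}$ solves the equation on $[t_1,T/\la]$ up to an error $R^CS^{-1/2}$ in $L^1_tL^2_x$.

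At time $t_1$, formula \eqref{eq:factor} gives $V_g=e^{-it_1\Delta}h+O(1/S)$. Also
\[
V_{\psi g}-\chi V_g=(1-\chi)V_{\psi g}-\chi V_{(1-\psi)g}.
\]
The push-forward of the first term is $O(R^C/S)$. That of the second is at most $\|(1-\psi)g\|_2$, by injectivity. For large $A$, \eqref{eq:start} therefore yields
\[
e^{-it\Delta}\phi=\exp_*V_{\psi g}(t-t_0)+O(1/T).
\]
The preimage of $\supp\phi'$ is covered by $R^C$ discs of radius $r'$, and $r'/(t-t_0)\lesssim\la^{1/2}$. The pairing with $\phi'$ is thus at most $R^C(\la^{1/2}\rho)^{1/2}+O(1/T)=O(1/T)$, which suffices.

\subsection*{Wide packets}
Now fix $A$ and suppose that $r\ge S^{-6}\la^{-1/2}$. By \eqref{eq:packet}, $k=|\xi|\ge\la/2T$, and both packets lie at distance at least $R^{-C}$ from $P$. Take coordinates in which $x_0=0$ and $\xi=(k,0)$. We describe planar waves by their \emph{profiles} $B$, writing them as
\[
\la^{1/2}e^{i(x\cdot\xi-tk^2)}B(s,y),\qquad s=\la t,\quad y=\la^{1/2}(x-2t\xi).
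\]
Free solutions correspond to free profiles. The profile of $\phi$ is supported in $|y|\le1$ and has $H^2$ norm at most $R^C$.

Choose $d\approx\la^{-1/4}$ so that none of the points in (U1) lies on the lines $x_2=\pm d$. A \emph{sheet} is a local isometry $\iota:(\alpha,\beta)\times(-d,d)\to X_0$ with $(\alpha,\beta)$ maximal. Only the region $|x_1|\le3T^2$ matters. There, a sheet ends at exactly one cone point, say at $(\beta,\la^{-1/2}b_\iota)$. Continuing above or below that point gives two \emph{successors} $\iota^+$ and $\iota^-$, each of length $\gtrsim1$. By unique continuation, each of the maps $\iota\mapsto\iota^\pm$ is injective.

We keep only the sheet through $x_0$ and its descendants. By (U1) there are at most $R^C$ of them. Call $\iota$ \emph{active} from time $\la\alpha/2k$ until time $s_\iota=\la\beta/2k$.

Let $K=\la^{1/20}$. Fix a smooth $\chi:\RR\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put $\chi_\iota^\pm=\chi(\pm K(y_2-b_\iota))$. We assign a free profile $B_\iota$ to each sheet by the following rules.
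\begin{itemize}
\item The first sheet carries the profile of $\phi$ at $s=0$.
\item At time $s_\iota$, the sheet $\iota$ passes $\chi^\pm_\iota B_\iota$ to $\iota^\pm$.
\item A new sheet starts with the sum of what it receives.
\end{itemize}
A sheet receives at most two terms, and they have disjoint supports. The evolution of the vector of active profiles is therefore a contraction in $\ell^2L^2$. Applying Leibniz's rule at each of the at most $R^C$ cuts gives
\begin{equation}\label{eq:H2}
\|B_\iota\|_{H^2}\le R^CK^2.
\end{equation}
The cuts involve only $y_2$. Hence $B_\iota(s)$ is obtained from the initial profile by an operator $e^{is\partial_1^2}\otimes V_\iota(s)$ with $\|V_\iota(s)\|\le1$. The one-dimensional dispersive estimate gives
\begin{equation}\label{eq:disp}
\|B_\iota(s)\|_{L^\infty_{y_1}L^2_{y_2}}\lesssim s^{-1/2}.
\end{equation}

Next we show that each cut removes little mass:
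\begin{equation}\label{eq:loss}
\|\mathbf 1_{|y_2-b_\iota|\le2/K}\,B_\iota(s_\iota)\|_2\le R^CK^{-1/4}.
\end{equation}
Let $h\in L^2(\RR)$ have norm one and be supported within $2/K$ of $b_\iota$. By duality it suffices to bound $V_\iota(s_\iota)^*h$ on $[-1,1]$.

Let $(s',b')$ run over the times and positions of the cuts in the ancestry of $\iota$, together with $(0,0)$. In each case $\sigma=s_\iota-s'\ge R^{-C}$. Call $(b_\iota-b')/2\sigma$ a \emph{critical frequency}. Remove from $\hat h$ the $K^{1/2}$-neighborhoods of the critical frequencies, using a cutoff with Lipschitz constant $K^{-1/2}$. Since $|\hat h|\lesssim K^{-1/2}$, this changes $h$ by at most $R^CK^{-1/4}$.

What remains is a sum of at most $R^C$ functions $h_j$. Each has its Fourier support in one interval between critical frequencies, and satisfies $\|(y-b_\iota)h_j\|_2\lesssim K^{-1/2}$. By the one-dimensional form of \eqref{eq:factor} and the inequality $|e^{ix^2}-1|\le2|x|$, the free backward evolution of $h_j$ at time $s'$ is supported in $b_\iota-2\sigma\supp\hat h_j$, up to an error $R^CK^{-1/2}$. This set lies on one side of $b'$, at distance greater than $2$.

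Up to such errors, each adjoint cut therefore either passes $h_j$ intact to one predecessor or discards it, and at time $0$ it misses $[-1,1]$. The errors add because the evolution is a contraction. This proves \eqref{eq:loss}.

We now transfer the profiles to $X$. Let $\varphi(y)$ be a cutoff to $|y|\le\la^{1/8}$, and let $\tau=\la^{-1/4}$.
\begin{itemize}
\item While $\iota$ is active and $s$ is at least $\tau$ from both ends of its active period, push forward by $\iota$ the wave with profile $\varphi B_\iota(s)$.
\item For $|s-s_\iota|<\tau$, use the two frozen profiles $\varphi\chi_\iota^\pm B_\iota(s_\iota)$. Push them forward by the continuations of $\iota$ above and below the cone point, respectively.
\end{itemize}
These waves occupy discs of radius $\la^{-3/8}$, which move a distance between $\tau/T$ and $2T\tau$ when $s$ increases by $\tau$. Their sum $U$ is thus well defined and compactly supported in $X_0$, and $U(0)=\phi$.

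By (U2), \eqref{eq:H2} and \eqref{eq:loss}, the jumps of $U$ and the $L^1_tL^2_x$ norm of $(D_t+\Delta)U$ between them add up to at most
\[
R^C\big(\la^{-1/8}K^2+\tau K^4+K^{-1/4}\big)\lesssim R^C\la^{-1/80}.
\]
The three terms come from $\varphi$, from freezing, and from the cuts. It therefore suffices to bound $\langle U(t),\phi'\rangle$.

The frozen terms lie within $O(T\tau)$ of $P$, so they miss $\phi'$. If the term belonging to $\iota$ meets $\supp\phi'$, then near $2t\xi$ the function $\phi'\circ\iota$ is a rigid copy of $\phi'$. Its center is within $2\la^{-3/8}$ of $2t\xi$. Call its frequency $\xi'_\iota$. If $|\xi'_\iota-\xi|\ge\la^{3/4}$, one integration by parts bounds the contribution of $\iota$ by $R^CK^2\la^{-1/4}$.

Suppose that two sheets both have $|\xi'_\iota-\xi|<\la^{3/4}$. By (U1), in the coordinates of the initial chart they differ near $2t\xi$ by some $g\in\Gamma_n$. This $g$ moves a point of norm $O(T^2)$ by $O(\la^{-3/8})$, and its linear part moves a unit vector by $O(T\la^{-1/4})$. If $g$ preserves orientation, then
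\[
|g|\lesssim T^3\la^{-1/4}\ll1/\cD(n).
\]
Hence $g=\mathrm{id}$ and the two sheets coincide. At most two sheets remain, and by \eqref{eq:disp} each contributes $O(s^{-1/2})$. This proves Proposition \ref{prop:corr}, and with it Theorem \ref{thm:escs}. \qed

\section{Polygons from interval exchanges}\label{sec:iet}

We turn to Theorem \ref{thm:sharp}, and first construct the polygons. Let $\varpi$ be a permutation of $\{1,\dots,N\}$ with $\varpi(1)=N$; in particular it is irreducible. For $a\in(0,\infty)^N$, put $|a|=\sum a_j$ and divide $(0,|a|)$ into consecutive open intervals $I_j$ of lengths $a_j$. The interval exchange $E_a$ moves $I_j$ to the $\varpi(j)$-th position, by a translation $\delta_j$.

\begin{definition}
A polygon \emph{carries} $(a,\ell)\in(0,\infty)^{2N}$ if it contains the rectangle $\mathcal R=(-\frac12,\frac12)\times(0,|a|)$ and the following holds for each $j$. The billiard trajectories leaving $\{0\}\times I_j$ in the direction $(1,0)$ avoid the vertices and hit a common sequence of sides, of even length. After distance $\ell_j$ they reach $\{0\}\times(I_j+\delta_j)$ in the direction $(1,0)$. They meet $\mathcal R$ only in their first and last segments.
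\end{definition}

Following these trajectories defines a folding map $\Phi_j$ from $(-\frac12,\ell_j+\frac12)\times I_j$ into the polygon. It is the identity near $x_1=0$, and the translation by $(-\ell_j,\delta_j)$ near $x_1=\ell_j$. Define $\Phi_{j*}$ by summing over preimages, with a change of sign at each reflection in the Dirichlet case. It sends test functions to smooth functions that vanish near the vertices and satisfy the boundary condition, and it commutes with $\Delta$.

\begin{lemma}\label{lem:family}
There is a family of simply connected rational polygons, parametrized by an open set $\cO\subset\RR^{2N}$, with the following property. For each nonempty open $\cO'\subset\cO$ there are
\begin{itemize}
\item a vector $a^0=(a_*,0,\dots,0,a_*)$ with $a_*>0$, and a positive vector $\ell^0\in\QQ^N$;
\item a linear isomorphism $L$ of $\RR^{2N}$ with $L(a^0,\ell^0)\in\cO'$,
\end{itemize}
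such that the polygon with parameter $L(a,\ell)$ carries $(a,\ell)$ for all positive $(a,\ell)$ near $(a^0,\ell^0)$. The sequences of sides do not depend on $(a,\ell)$.
\end{lemma}

\begin{proof}
The floor of the polygon is the graph of a continuous function vanishing at $x_1=0$. It has slope $1$ on the interval of length $a_j$ centered at $j$, slope $-1$ on the interval of length $a_j$ centered at $-\varpi(j)$, and slope $0$ elsewhere. These two ramps span the heights $I_j$ and $I_j+\delta_j$, respectively.

For $1\le|i|\le N$, choose a point $P_i$ on the line $x_1=i$ at height greater than $2$. Choose these points on a strictly concave graph, and so that each chord $P_jP_{-\varpi(j)}$ has direction in $\pi\QQ$. At the two ends of this chord place mirrors of horizontal extent $2\eta_0$. Incline them so that an upward ray is reflected along the chord and then straight down. Raise both mirrors by $b_j$.

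The polygon is a tall box over $[-N-1,N+1]$, with the region below the floor and the vertical columns above the mirrors removed. It is simply connected and rational.

Let $\eta_0$ be small, and let $0<a_j<\eta_0$ and $|b_j|<\eta_0$. By concavity, the beam from $\{0\}\times I_j$ meets only its two ramps and its two mirrors. Thus the polygon carries $(a,\ell)$, where $\ell_j$ is $2b_j$ plus an affine function of $a$. We use $(a,\ell)$ as the parameter; it ranges over an open set $\cO$.

Next we use Rauzy induction (see \cite{Viana}). Every loop at $\varpi$ in the Rauzy diagram gives a nonnegative matrix $B\in GL_N(\ZZ)$ with the following property. For all positive $a$, the exchange $E_a$ is the first return map of $E_{Ba}$ to $(0,|a|)$. Its $j$-th interval follows a fixed itinerary, visiting the $i$-th interval of $E_{Ba}$ exactly $B_{ij}$ times.

For almost every length vector, the nested cones produced by the induction shrink to its ray \cite{Masur,Veech}. Since Rauzy diagrams are strongly connected, every finite path extends to a loop. Hence $B([0,\infty)^N\setminus\{0\})$ can be placed inside any given open cone of positive vectors.

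The map $L(a,\ell)=(Ba,(B^T)^{-1}\ell)$ then has the carrying property. Suitable choices of $B$, of $a_*$ and of a rational $\ell^0$ put $L(a^0,\ell^0)$ in $\cO'$.
\end{proof}

\section{Solutions that do not disperse}

Fix $0<\ep<1$, and put $\kappa=\ep/30$ and $m=\lceil3/\kappa\rceil$. The basic filter will multiply a wave by
\begin{equation}\label{eq:blaschke}
\frac{(1-i)e^{i\theta}-1}{e^{i\theta}-1-i}=ie^{i\theta+iF(\theta)},\qquad F(\theta)=-2\arg\Big(1-\frac{e^{i\theta}}{1+i}\Big).
\end{equation}
The function $F$ is real analytic, periodic and nonconstant.

\begin{lemma}\label{lem:jet}
There are $v_1,\dots,v_M\in\RR^2$ with $\sum v_k=0$ for which the following holds. The map that sends $\theta\in\RR^M$ to the Taylor coefficients of orders $1,\dots,m$ at $\zeta=0$ of $\sum_kF(\theta_k+v_k\cdot\zeta)$ has a zero at which its differential is onto.
\end{lemma}

\begin{proof}
The coefficient vectors of the functions $F'(\theta+v\cdot\zeta)$ span the whole space. Indeed, a functional annihilating them gives an identity $\sum_{j=1}^mF^{(j+1)}(\theta)p_j(v)=0$ with $p_j$ homogeneous of degree $j$, and this forces every $p_j$ to vanish. Choose finitely many pairs $(\theta_k,v_k)$ that span, and add one more so that $\sum v_k=0$.

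Now replace each pair by the pairs $(\theta_k+2\pi l/J,v_k)$, $0\le l<J$. Summing over $l$ retains only the Fourier modes of $F$ divisible by $J$, so the coefficients tend to $0$ as $J\to\infty$. As a function of the variables with $l=0$, the map is a fixed submersion plus a constant. For large $J$ it therefore has a regular zero nearby.
\end{proof}

\subsection*{The parameters}
Let $N=3M+2$. Define $\varpi$ by listing the intervals before and after the exchange:
\begin{align*}
&\mathsf A,\quad \sC_1,\sS_1,\sR_1,\quad \sC_2,\sS_2,\sR_2,\quad\dots,\quad \sC_M,\sS_M,\sR_M,\quad\mathsf Z;\\
&\mathsf Z,\quad \sS_M,\sR_1,\sC_1,\quad \sS_1,\sR_2,\sC_2,\quad\dots,\quad \sS_{M-1},\sR_M,\sC_M,\quad\mathsf A.
\end{align*}
Here $\sC_k$ will be the $k$-th beam splitter, $\sR_k$ its feedback loop, and $\sS_k$ the link to the next splitter.

Fix $\cO'$, and take $a^0$, $\ell^0$ and $L$ from Lemma \ref{lem:family}. Choose an integer $Q\ge8$ with $Q\ell^0\in\ZZ^N$, and let $\la\to\infty$ through $2\pi Q\ZZ$. Constants may depend on everything except $\la$. Put
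\[
K=\la^\kappa,\quad h=\la^{-1/2},\quad w=K^4h,\quad n_k=\Big\lfloor\frac{\la w^2}{4\pi\ell^0_{\sC_k}}\Big\rfloor\approx K^8,\quad\gamma_k=K^2h\,v_{k,2}.
\]
Give $\mathsf A$ and $\mathsf Z$ the length $a_*$, give $\sS_k$ and $\sR_k$ the length $w/2$, and give $\sC_k$ the length $n_kw+\gamma_k$. Let $y_k-w/4$ be the left endpoint of $\sC_k$, and set $y_{M+1}=y_1$. The midpoints of $\sS_k$ and $\sR_k$ are $y_k+n_kw+\gamma_k$ and $y_k+(n_k+\frac12)w+\gamma_k$. The translations are
\begin{equation}\label{eq:shifts}
\delta_{\sC_k}=w,\qquad\delta_{\sR_k}=-n_kw-\gamma_k,\qquad\delta_{\sS_k}=y_{k+1}-y_k-n_kw-\gamma_k.
\end{equation}

Let $e_k$ be a point of $(2\pi/\la)\ZZ$ nearest to $K^5h\,v_{k,1}$. Put $\ell_j=\ell_j^0+\ep_j$, where
\[
\ep_{\sR_k}=e_k+\theta_k/\la,\qquad\ep_{\sS_M}=\theta_0/\la,\qquad\ep_j=0\ \text{otherwise}.
\]
The bounded numbers $\theta_0,\dots,\theta_M$ will be chosen below. Since $K^{12}h\to0$, we have $(a,\ell)\to(a^0,\ell^0)$. For large $\la$, a polygon in $\cO'$ therefore carries $(a,\ell)$.

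\subsection*{The waves}
Write $\xi=(\la,0)+\eta$, and set
\[
\mu=\eta_1+\frac{|\eta|^2}{2\la}=\frac{|\xi|^2-\la^2}{2\la},\qquad\zeta=(K^5h\eta_1,\,K^2h\eta_2).
\]
We use $(\mu,\eta_2)$ as coordinates on $\xi_1>0$. Fix $0\le\varphi\in C_c^\infty(-1,1)$ with $\varphi(0)=1$. To a symbol $\sigma(\eta)$ we associate the free solution
\[
W[\sigma](t,x)=\sum_{\mu\in2\pi Q\ZZ}\varphi(K^6h\mu)\int\varphi(K^3h\eta_2)\,\sigma(\eta)\,e^{i(x\cdot\xi-t|\xi|^2)}\,d\eta_2.
\]
Only frequencies with $|\zeta|\lesssim1/K$ occur. For fixed $\eta_2$ the values of $\xi_1$ are $1$-separated, so Plancherel's theorem gives, on bounded sets,
\begin{equation}\label{eq:WL2}
\|\partial_x^\alpha W[\sigma](t)\|_{L^2}\lesssim\la^{|\alpha|+1/2}\sup|\sigma|.
\end{equation}
The supremum is taken over the frequencies that occur. Since $\ell_j^0(\la+\mu)\in2\pi\ZZ$, we have $W[\sigma](t,x_1+\ell_j,x_2-\delta_j)=W[z_j\sigma](t,x)$, where
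\begin{equation}\label{eq:z}
z_j=\exp i\Big(\ep_j(\la+\eta_1)-\delta_j\eta_2-\frac{\ell_j^0|\eta|^2}{2\la}\Big).
\end{equation}
We seek symbols $\sigma_j$ such that $W[\sigma_j]$ is concentrated in $x_2\in I_j$ and $\sum_j(1-z_j)\sigma_j$ is very small.

Define $\nu_k$ and $G_k$ by
\[
2\pi\nu_k=w\eta_2+\frac{\ell^0_{\sC_k}|\eta|^2}{2\la},\qquad G_k=e^{-2\pi in_k\nu_k+i\pi\nu_k^2/2}.
\]
Then $z_{\sC_k}=e^{-2\pi i\nu_k}$. Our choice of $n_k$ cancels the $\eta_2^2$ term in the phase of $G_k$, up to $O(\eta_2^2/\la)$. In the variable $\zeta$, the polynomials $|\eta|^2/\la$, $n_k\eta_1^2/\la$ and $w\eta_2|\eta|^2/\la$ have coefficients $O(K^{-4})$, $O(K^{-2})$ and $O(K^{-2})$. Therefore
\begin{equation}\label{eq:G}
G_k=\exp i\big(-n_kw\eta_2+o(1)\big).
\end{equation}
Here and below, $o(1)$ is a real function of $(\theta,\zeta)$ that tends to zero with all derivatives on compact sets. By \eqref{eq:shifts} and \eqref{eq:z},
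\[
\tau_k:=z_{\sR_k}G_k=\exp i\big(\theta_k+v_k\cdot\zeta+o(1)\big).
\]

Starting from $\alpha_1=1$, define recursively
\begin{gather*}
\beta_k=\frac{(1-i)\tau_k-1}{\tau_k-1-i}\,\alpha_k,\qquad\beta_k'=\frac{-i}{\tau_k-1-i}\,\alpha_k,\\
\sigma_{\sS_k}=e^{-iy_k\eta_2}G_k\beta_k,\qquad\sigma_{\sR_k}=e^{-iy_k\eta_2}G_ke^{-i\pi\nu_k}\beta_k',\qquad\alpha_{k+1}=e^{iy_{k+1}\eta_2}z_{\sS_k}\sigma_{\sS_k}.
\end{gather*}
Put $\sigma_{\mathsf A}=\sigma_{\mathsf Z}=0$ and
\begin{equation}\label{eq:sigmaC}
\sigma_{\sC_k}=e^{-iy_k\eta_2}\,\frac{\alpha_k+e^{-i\pi\nu_k}\tau_k\beta_k'-G_k\big(\beta_k+e^{-i\pi\nu_k}\beta'_k\big)}{1-e^{-2\pi i\nu_k}}.
\end{equation}

The key point is that this quotient is smooth; this is the Talbot effect. Indeed, $G_k=1$ when $\nu_k$ is an even integer, $G_k=i$ when $\nu_k$ is an odd integer, and
\[
\alpha_k+\tau_k\beta_k'=\beta_k+\beta_k',\qquad\alpha_k-\tau_k\beta_k'=i(\beta_k-\beta_k').
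\]
So the numerator vanishes whenever $\nu_k\in\ZZ$. At fixed $\mu$ its $\nu_k$-derivative is $O(K^8)$, which gives $|\sigma_{\sC_k}|\lesssim K^8$.

By construction,
\[
(1-z_{\sC_k})\sigma_{\sC_k}+(1-z_{\sR_k})\sigma_{\sR_k}+(1-z_{\sS_k})\sigma_{\sS_k}=e^{-iy_k\eta_2}\alpha_k-e^{-iy_{k+1}\eta_2}\alpha_{k+1}.
\]
The sum over $k$ telescopes to $e^{-iy_1\eta_2}(1-\alpha_{M+1})$. From \eqref{eq:blaschke}, \eqref{eq:shifts}, \eqref{eq:G} and $\sum v_k=0$, we find $\alpha_{M+1}=e^{i\Theta}$, where
\[
\Theta=\frac{M\pi}2+\sum_{k=0}^M\theta_k+\sum_{k=1}^MF(\theta_k+v_k\cdot\zeta)+o(1).
\]
Regular zeros persist under small perturbations, and $\theta_0$ adjusts the constant term. By Lemma \ref{lem:jet} we can thus choose bounded $\theta_0,\dots,\theta_M$ so that $\Theta=O(|\zeta|^{m+1})$. On the frequencies that occur,
\begin{equation}\label{eq:match}
\sum_j(1-z_j)\sigma_j=O(K^{-m})=O(\la^{-3}).
\end{equation}

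\subsection*{Localization}
Call a function \emph{negligible} if it and its derivatives are $O(\la^{-\infty})$, uniformly in $t$ and for bounded $x$. Say that $\sigma$ is \emph{centered at} $y$ if $e^{iy\eta_2}\sigma$ is bounded in $C^\infty(|\zeta|\le1)$, uniformly in $\la$.

Let $\sigma$ be centered at $y$, let $z=z_{\sC_k}$, and let $r\in\ZZ$. In $W[z^r\sigma]$, use the integration variable $K^3h\eta_2$. The amplitude, including the factor $e^{-ix_1|\eta|^2/2\la}$, is bounded in $C^\infty$. The phase $(x_2-y)\eta_2-2\pi r\nu_k$ has derivative
\[
K\Big(\frac{x_2-y}{w}-r\Big)+O(|r|K^{-6}),
\]
and its higher derivatives are $O(|r|K^{-6})$. Integration by parts gives three conclusions.
\begin{itemize}
\item[(a)] $W[\sigma]$ is negligible for $|x_2-y|\ge w/8$.
\item[(b)] $\sum_{r\ge0}W[z^r\sigma]$ is negligible for $x_2\le y-w/8$.
\item[(c)] $\sum_{r\le-1}W[z^r\sigma]$ is negligible for $x_2\ge y-7w/8$.
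\end{itemize}

Statement (a) applies to $\sigma_{\sS_k}$ and $\sigma_{\sR_k}$, which are centered at $y_k+n_kw$ and $y_k+(n_k+\frac12)w$. The symbol $\sigma'=(1-z)\sigma_{\sC_k}$ is a sum of four symbols centered in $[y_k,y_k+(n_k+\frac12)w]$. Since $\sigma_{\sC_k}$ is smooth, $W[z^r\sigma_{\sC_k}]\to0$ pointwise as $|r|\to\infty$. Hence
\[
W[\sigma_{\sC_k}]=\sum_{r\ge0}W[z^r\sigma']=-\sum_{r\le-1}W[z^r\sigma'].
\]
By (b) and (c), this is negligible unless $y_k-\frac w8\le x_2\le y_k+n_kw-\frac{3w}8$. Since $|\gamma_k|\ll w$, every $W[\sigma_j]$ is negligible outside $I_j$ and within $w/10$ of its endpoints.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\chi_j\in C_c^\infty(I_j)$ be cutoffs at scale $w$, equal to $1$ at distance at least $w/10$ from the endpoints. Let $\psi$ be smooth, with $\psi=0$ on $(-\infty,-\frac13]$ and $\psi=1$ on $[-\frac14,\infty)$. Define
\[
U=\sum_j\Phi_{j*}\Big[\chi_j(x_2)\big(\psi(x_1)-\psi(x_1-\ell_j)\big)W[\sigma_j]\Big].
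\]
This lies in the domain of $\Delta$. Up to negligible terms, $(D_t+\Delta)U$ is supported in $\mathcal R$ and equals $[\Delta,\psi]\,W[\sum_j(1-z_j)\sigma_j]$ there. By \eqref{eq:WL2} and \eqref{eq:match},
\begin{equation}\label{eq:U}
\|(D_t+\Delta)U(t)\|_2\lesssim\la^{-3/2},\qquad\|U(0)\|_2+\la^{-2}\|\Delta U(0)\|_2\lesssim K^8\la^{1/2}.
\end{equation}

Let $y_*=y_1+n_1w$. Given $t$, choose $x_*\in[0,1/Q)$ with $x_*-2\la t\in Q^{-1}\ZZ$. On the square $\Sigma_t$ of side $h$ centered at $(x_*,y_*)$, we have $U=W[\sigma_{\sS_1}]$. The symbol $e^{iy_*\eta_2}\sigma_{\sS_1}$ is a unimodular constant up to $O(1/K)$. The remaining phase is
\[
\la x_1-t\la^2+\mu(x_1-2\la t)+(x_2-y_*)\eta_2-\frac{x_1|\eta|^2}{2\la}.
\]
On $\Sigma_t$ it equals $\la x_1-t\la^2+O(K^{-3})$ modulo $2\pi$. There is thus no cancellation, and
\begin{equation}\label{eq:lower}
|U(t)|\gtrsim K^{-9}\la\ \text{ on }\Sigma_t,\qquad\|U(t)\|_{L^2(\Sigma_t)}\gtrsim K^{-9}\la^{1/2}.
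\end{equation}
By \eqref{eq:U} and Duhamel's formula, the second bound also holds for $e^{-it\Delta}U(0)$ when $0\le t\le1$. Apply H\"older's inequality on $\Sigma_t$, which has area $1/\la$, and note that $K^{-17}\gg\la^{-\ep}$. For large $\la$, a multiple $f$ of $U(0)$ then satisfies
\begin{equation}\label{eq:final}
\|f\|_2+\la^{-2}\|\Delta f\|_2\le1,\qquad\inf_{0\le t\le1}\|e^{-it\Delta}f\|_q\ge\la^{\frac12-\frac1q-\ep}\quad\text{for all }q\ge2.
\end{equation}

Now keep $\la$ and the planar test functions fixed, and perturb $(a,\ell)$ slightly. The folding maps vary continuously, so \eqref{eq:U} and \eqref{eq:lower} persist for $0\le t\le1$. Hence \eqref{eq:final} can be achieved, for both boundary conditions, on a nonempty open subset of $\cO'$.

Since $\cO'$ was arbitrary, for each integer $J$ there is an open dense subset of $\cO$ on which \eqref{eq:final} holds with some $\la\ge J$. By Baire's theorem, some polygon of the family satisfies \eqref{eq:final} along a sequence $\la\to\infty$. For $0\le s\le2$ the corresponding data have $\|f\|_{H^s}\lesssim\la^s$, so \eqref{eq:str} forces $s\ge\frac1p-\ep$. Negative $s$ is excluded by conservation of mass.
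\end{proof}

\begin{thebibliography}{99}

\bibitem{BMW} D. Baskin, J. L. Marzuola and J. Wunsch, \emph{Strichartz estimates on exterior polygonal domains}, arXiv:1211.1211.

\bibitem{BK} M. V. Berry and S. Klein, \emph{Integer, fractional and fractal Talbot effects}, J. Modern Opt. 43 (1996).

\bibitem{BFHM} M. D. Blair, G. A. Ford, S. Herr and J. L. Marzuola, \emph{Strichartz estimates for the Schr\"odinger equation on polygonal domains}, J. Geom. Anal. 22 (2012); arXiv:1003.0666.

\bibitem{BHS} M. D. Blair, X. Huang and C. D. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on negatively curved compact manifolds}, J. Funct. Anal. 287 (2024).

\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Structure of wave functions of pseudointegrable billiards}, Phys. Rev. Lett. 92 (2004), 244102.

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).

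\bibitem{B98} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).

\bibitem{BPST} N. Burq, F. Planchon, J. Stalker and A. S. Tahvildar-Zadeh, \emph{Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential}, J. Funct. Anal. 203 (2003).

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

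\bibitem{CS} P. Constantin and J.-C. Saut, \emph{Local smoothing properties of dispersive equations}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Ford} G. A. Ford, \emph{The fundamental solution and Strichartz estimates for the Schr\"odinger equation on flat Euclidean cones}, Comm. Math. Phys. 299 (2010).

\bibitem{FU} O. Friedland and H. Uebersch\"ar, \emph{Superscarred quasimodes on flat surfaces with conical singularities}, arXiv:1909.09798.

\bibitem{HK} S. Herr and B. Kwak, \emph{Strichartz estimates and global well-posedness of the cubic NLS on $\mathbb T^2$}, Forum Math. Pi 12 (2024).

\bibitem{HS} X. Huang and C. D. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on compact manifolds with nonpositive sectional curvature}, J. Spectr. Theory, doi:10.4171/jst/551.

\bibitem{IP} A. D. Ionescu and B. Pausader, \emph{The energy-critical defocusing NLS on $\mathbb T^3$}, Duke Math. J. 161 (2012).

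\bibitem{KR} V. Kaloshin and I. Rodnianski, \emph{Diophantine properties of elements of $SO(3)$}, Geom. Funct. Anal. 11 (2001).

\bibitem{KV} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, Clay Math. Proc. 17 (2013).

\bibitem{ML} C. K. Madsen and G. Lenz, \emph{Optical all-pass filters for phase response design with applications for dispersion compensation}, IEEE Photon. Technol. Lett. 10 (1998).

\bibitem{Masur} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem{MVV} A. Moyua, A. Vargas and L. Vega, \emph{Restriction theorems and maximal operators related to oscillatory integrals in $\RR^3$}, Duke Math. J. 96 (1999).

\bibitem{Quinn} C. Quinn, \emph{Lossless Strichartz estimates on rectangular tori over short time intervals}, arXiv:2601.09895.

\bibitem{SP} L. B. Soldano and E. C. M. Pennings, \emph{Optical multi-mode interference devices based on self-imaging: principles and applications}, J. Lightwave Technol. 13 (1995).

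\bibitem{Veech} W. A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem{Viana} M. Viana, \emph{Ergodic theory of interval exchange maps}, Rev. Mat. Complut. 19 (2006), 7--100.

\end{thebibliography}

\end{document}
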